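\documentclass[12pt]{article}
\usepackage[british]{babel}
\usepackage[T1]{fontenc}
\usepackage{lmodern,dsfont,amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathds{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Bounds on the critical exponents of the stochastic\\ sandpile model in dimensions two, three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stationary state of the driven-dissipative stochastic sandpile model in a box of radius $L$ in $\Z^d$. For every $d\ge2$, we show that the number of particles fluctuates by at most $L^{d/2+o(1)}$. For $d=2,3,4$, we show that avalanches have at most $L^{(d+4)/2+o(1)}$ topplings, and we prove power-law lower bounds on their size and radius. The size exponent is therefore at most $4/3$, $10/7$ and $3/2$ respectively, so avalanches are not mean-field in dimensions two and three. The main tool is a bounded differences inequality in which resampling one coordinate may be compensated by a measure-preserving shift of all the coordinates.
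\end{abstract}

\section{Introduction}\label{intro}
In the abelian stochastic sandpile model, a variant of Manna's model~\cite{Man91}, a site holding two or more particles \emph{topples} by sending two of them to independent random neighbours. When particles are added one at a time to a large box and are lost at its boundary, the system is believed to become critical by itself. The avalanches should then obey power laws, whose exponents take their mean-field values from dimension four upwards and differ from them below it. In this paper we prove bounds on these exponents. The bounds equal the mean-field values for $d=4$ and exclude them for $d=2,3$. For the size exponent they are within $5\%$ of the simulated values. To our knowledge, nothing beyond elementary counting bounds was known about these exponents in any of these dimensions.

We review the background in \S\ref{background}, state the results in \S\ref{model} and outline the method in \S\ref{method}. In \S\ref{rep:sec} we represent the stationary state as the least solution of an equation in a shift-invariant random environment. In \S\ref{conc:sec} we develop the concentration strategy: \S\ref{shift:subsec} contains the general inequality, \S\ref{net:subsec} makes local estimates uniform over boundary conditions, and \S\ref{block:subsec} combines the two. In \S\ref{main:sec} we run an induction on scales and deduce the theorems.

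\subsection{Background}\label{background}
Most rigorous work on this model concerns its conservative version on the infinite lattice. The critical density is positive~\cite{RS12,ST17} and smaller than one~\cite{HHRR22,CFT24}. On the line, Podder and Rolla~\cite{PR21} showed that it is at least $\frac12$, using the randomization of parities by many walks. Following~\cite{RS12}, they list the critical behaviour and its exponents among the main open questions. For the driven-dissipative version, Campailla and Forien~\cite{CF26} found an exact sampling procedure, and the mixing time on an interval is linear~\cite{CKSU26}.

The physical prediction is that the size $\mathsf S$ of a stationary avalanche satisfies $\Prob[\mathsf S>s]\approx s^{1-\tau}$ up to a cutoff $L^D$. The mean-field values are $\tau=\frac32$ and $D=4$, and a mean-field avalanche travels a distance $r$ with probability of order $r^{-2}$. The model is expected to share its exponents with an elastic interface at depinning~\cite{LDW15}. If $\zeta$ is the roughness exponent of that interface, then $D=d+\zeta$ and $\tau=2-2/D$, and the number of particles should fluctuate by $L^{d+\zeta-2}$~\cite{Wie24}. Fluctuations of central limit order correspond to Larkin's exponent $\zeta=(4-d)/2$~\cite{Lar70}. In this language, we prove that $\zeta\le(4-d)/2$ for $2\le d\le4$.

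The closest rigorous results concern related models. For activated random walks on an interval, Johnson, Junge and Meisel~\cite{JJM26}, building on~\cite{HJJ24}, improve the counting bound $1/r$ on the tail of the avalanche radius by a diverging factor, and they raise the problem of improving the exponent. See~\cite{LS24} for conjectures in higher dimensions. For the deterministic sandpile, exponent inequalities are proved in~\cite{BHJ17} and mean-field exponents for $d\ge5$ in~\cite{Hut20}. Those proofs use a bijection with spanning trees, which is not available here.

\subsection{Description of the model and results}\label{model}
Let $d\ge2$. A \emph{cube} of radius $b$ is a set $B(x,b)=\{y\in\Z^d:|y-x|_\infty\le b\}$, and $V=B(0,L)$. A site is \emph{unstable} if it holds at least two particles. When it topples, two particles leave it, each to an independent uniformly chosen neighbour. Particles that leave $V$ are lost. One step of the driven-dissipative chain adds a particle at a uniform site of $V$ and topples unstable sites until none remain. These topplings form an \emph{avalanche}. The chain has a unique stationary distribution $\pi$ on $\{0,1\}^V$, and $\pi$ is also preserved when the particle is added at any fixed site~\cite[\S2]{CF26}.

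Consider one step started from $\pi$. Let $\mathsf S$ be the number of topplings. Let $\mathsf R$ be the largest $\ell^\infty$ distance from the added particle to a toppled site, with $\mathsf R=0$ if nothing topples.

\begin{theorem}\label{avalanches}
Let $d\in\{2,3,4\}$ and $\eps,p>0$. For all large $L$:
\begin{enumerate}[(i)]
\item $\Prob[\mathsf S>L^{(d+4)/2+\eps}]\le L^{-p}$;
\item $\Ex[\min\{\mathsf S,s\}]\ge s^{4/(d+4)-\eps}$ whenever $L^\eps\le s\le L^{(d+4)/2}$;
\item $\Prob[\mathsf R\ge r]\ge r^{-d/2-\eps}$ for all integers $r\in[L^\eps,L^{1-\eps}]$;
\item some particle leaves $V$ with probability at least $L^{-d/2-\eps}$.
\end{enumerate}
\end{theorem}

Since $\Ex[\min\{\mathsf S,s\}]=\int_0^s\Prob[\mathsf S>t]\,dt$, the exponents, if they exist, satisfy $D\le\frac{d+4}2$ and $\tau\le2-\frac4{d+4}$. The table compares these bounds with simulations~\cite{HPC11,HP12}.
\[
\begin{array}{c|cc|cc}
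d&\text{bound on }\tau&\text{simulated}&\text{bound on }D&\text{simulated}\\ \hline
2&4/3\approx1.33&1.27&3&2.75\\
3&10/7\approx1.43&1.41&3.5&3.37
\end{array}
\]
For $d=2,3$, parts (ii) and (iii) contradict the mean-field laws whether or not the exponents exist.

Theorem~\ref{avalanches} follows from a bound on fluctuations that holds in every dimension $d\ge2$. Put
\[
\chi=\max\Big\{\frac{4-d}2,\,0\Big\}.
\]
Let $G_B$ be the Green function of simple random walk killed on leaving $B$, and let $\|\cdot\|$ be the supremum norm. Given $\eta\sim\pi$, a cube $B\subseteq V$ and $\sigma:B\to\mathbb N_0$, let $u_{B,\sigma}(x)$ be the number of topplings at $x$ when $\eta+\sigma$ is stabilized inside $B$, with no toppling outside $B$.

\begin{theorem}\label{fluctuations}
Let $d\ge2$ and $\eps,p>0$. There is $K$ such that, for all large $L$, each of the following inequalities holds with probability at least $1-L^{-p}$.
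\begin{enumerate}[(i)]
\item The number of particles $|\eta|$ satisfies $\big||\eta|-\Ex|\eta|\big|\le L^{d/2+\eps}$.
\item Let $B=B(x,b)$, $b\ge1$, where either $B=V$ or $B(x,Kb)\subseteq V$, and let $\sigma$ have at most $L^p$ particles. Then
\[
\|2u_{B,\sigma}-G_B\sigma\|\le L^\eps\big(b^\chi+\|G_B\sigma\|^{1/2}\big).
\]
\end{enumerate}
\end{theorem}

All our bounds are one-sided. We do not prove that the exponents exist. Nor do we prove hyperuniformity, the prediction that the exponent $d/2$ in part (i) can be lowered when $d\le3$.

\subsection{About the proof method}\label{method}
A direct use of McDiarmid's inequality~\cite{McD89} fails, because changing one toppling instruction can trigger a very large avalanche. However, the change can be \emph{compensated} by removing a few particles nearby. Moreover, removing particles is equivalent to shifting the instruction stacks, which preserves their law. This is the statistical tilt symmetry of interface models~\cite{NF93}.

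We show that these two facts imply concentration. We replace the quantity of interest by a threshold for the number of particles added near one block of sites. As in Loynes' construction for queues~\cite{Loy62}, the replacement changes the variable but not its law. The threshold has bounded differences with respect to that block. We average over the block, move the source of particles to the next block, and repeat.

The remaining difficulty is that the numbers of particles sent in the different directions fluctuate like a random walk, so no bounded compensation suffices. We therefore use periodic stacks in which any $W$ consecutive instructions are independent. Their fluctuations have order $\sqrt W$. Taking single sites as blocks gives odometer fluctuations $L^\chi W^{1/2}$. Once such a bound is known, a whole block can be compensated much more cheaply than its sites one by one, and this halves the exponent of $W$. Iteration removes that exponent altogether.

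\section{Site-wise representation}\label{rep:sec}
Let $\mathcal E$ be the set of the $2d$ unit vectors. For a cube $B=B(x,b)$, let $\partial B$ be the set of sites outside $B$ that have a neighbour in $B$. Let $P_B$ be the transition matrix of the walk killed outside $B$, so that $G_B=(1-P_B)^{-1}$. The function $k_B=(1-P_B)\1_B$ is non-negative, is supported on the inner boundary of $B$, and satisfies $G_Bk_B=1$. We use the following standard estimates~\cite{Law91,LL10}, where $j(z)$ is the $\ell^\infty$ distance from $z$ to $B^c$:
\begin{gather}
j(y)^2\le G_B\1_B(y)\le C(b+1)^2,\qquad \sum_{z:\,j(z)=i}G_B(y,z)\le Ci,\label{green1}\\
G_B(y,z)\le C(1+|y-z|)^{2-d}\log(b+2),\label{green2}\\
G_B(y,z)\ge cb^{2-d}\quad\text{for }y,z\in B(x,b/2),\ b\ge1.\label{green3}
\end{gather}

The $k$-th toppling at $x$ uses an \emph{instruction} $I_{x,k}\in\mathbb N_0^{\mathcal E}$, which records how many of the two particles go in each direction. In the sandpile model the instructions are i.i.d. After $u(z)$ topplings at each $z\in B$, a configuration $\eta$ becomes
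\begin{equation}\label{balance}
\eta(x)+\sum_{z\in B,\,z\sim x}\ \sum_{k=1}^{u(z)}I_{z,k}(x-z)-2u(x).
\end{equation}
The \emph{odometer} of $\eta$ in $B$ counts the topplings made during stabilization in $B$. It is the least $u:B\to\mathbb N_0$ for which \eqref{balance} is at most $1$ throughout $B$. This is the least action principle~\cite{FLP10,RS12}: the first site about to exceed such a $u$ would hold at most one particle.

\subsection{Least solutions}\label{least:subsec}
We need a version of \eqref{balance} with real masses. An \emph{environment} is a family of bounded functions $\omega_x:\R\to\R^{\mathcal E}$ such that
\[
\Gamma_{x,e}(t)=\frac t{2d}+\omega_{x,e}(t)
\]
is non-decreasing in $t$. We think of $\Gamma_{x,e}(t)$ as the mass sent from $x$ to $x+e$ once $x$ has received mass $t$. We write $\|\omega\|$ for the supremum of $|\omega_{x,e}(t)|$ over $t$, $e$ and the sites under consideration. For a real function $f$ on sites, define the \emph{shift} $(T_f\omega)_x(t)=\omega_x(t+f(x))$.

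Given a \emph{source} $\sigma:B\to\R$, we call $m:B\to\R$ a \emph{supersolution} for $(\omega,\sigma)$ if
\begin{equation}\label{super}
m(x)\ge\sigma(x)+\sum_{z\in B,\,z\sim x}\Gamma_{z,x-z}(m(z))\qquad\text{for all }x\in B,
\end{equation}
and a \emph{solution} if equality holds. If $m$ is defined on a cube $U\supseteq B$, its \emph{inflow} into $B$ is the source $\iota_Bm(x)=\sum_{z\in U\setminus B,\,z\sim x}\Gamma_{z,x-z}(m(z))$.

\begin{lemma}\label{least}
There is a least supersolution $m_B^\omega(\sigma)$. It is a solution, and it is non-decreasing in $\sigma$. Writing $w_B(\omega)=m^\omega_B(0)$, we have:
\begin{enumerate}[(i)]
\item $\|w_B(\omega)\|\le C(b+1)^2\|\omega\|$;
\item if $f=G_B\sigma$, then $m_B^\omega(\sigma+\sigma')=f+m_B^{T_f\omega}(\sigma')$, and in particular
\begin{equation}\label{tilt}
m_B^\omega(\sigma)=f+w_B(T_f\omega);
\end{equation}
\item if $B\subseteq U$ and $m=m^\omega_U(\sigma)$, then $m=m_B^\omega(\sigma+\iota_Bm)$ on $B$.
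\end{enumerate}
\end{lemma}
\begin{proof}
The right-hand side $\mathcal Fm$ of \eqref{super} is monotone in $m$ and differs from $\sigma+P_Bm$ by at most $2d\|\omega\|$. Hence $G_B(\sigma+2d\|\omega\|)$ is a supersolution, and every supersolution is at least $G_B(\sigma-2d\|\omega\|)$. An infimum of supersolutions is a supersolution, so there is a least one, $m$. Since $\mathcal Fm\le m$ is again a supersolution, $\mathcal Fm=m$. Monotonicity in $\sigma$ and (i) follow. Substituting $m=f+m'$ in \eqref{super} gives (ii). In (iii), the restriction of $m$ is a solution in $B$. Replacing it by a smaller solution would give a smaller supersolution in $U$.
\end{proof}

The mass \emph{retained} at $x$ by $w=w_B(\omega)$ is
\[
\rho_B(\omega)(x)=w(x)-\sum_e\Gamma_{x,e}(w(x))=-\sum_e\omega_{x,e}(w(x)).
\]
Summing the equations satisfied by $m=m^\omega_B(\sigma)$, we find that the total outflow is
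\begin{equation}\label{outflow}
\sum_{z\in B,\ z+e\notin B}\Gamma_{z,e}(m(z))=\sum_{x\in B}\sigma(x)-\sum_{x\in B}\rho_B(T_{G_B\sigma}\omega)(x).
\end{equation}

\subsection{Twisted stacks}\label{twist:subsec}
Fix an integer $W\ge1$ and a cyclic permutation $J$ of $\mathcal E$ of order $2d$, acting on $\R^{\mathcal E}$. Then $1-J$ is invertible on the vectors whose coordinates sum to zero. Take i.i.d.\ instructions $I_1,\dots,I_W$ and extend them to all $k\in\Z$ by $I_{k+W}=JI_k$. Since $JI_1$ has the law of $I_1$, this sequence is stationary. Its period divides $2dW$. Put
\[
X_k=I_k-\tfrac1d\mathbf 1,\qquad \xi(k)=-(1-J)^{-1}(X_{k+1}+\dots+X_{k+W}),
\]
so that $\xi$ is stationary and $\xi(k)-\xi(k-1)=X_k$. With $\theta$ independent and uniform on $[0,2)$, define
\[
\omega_x(t)=\xi\Big(\Big\lfloor\frac{t+\theta}2\Big\rfloor\Big)-\frac{(t+\theta)\bmod2}{2d}\,\mathbf 1 .
\]
The phase $\theta$ plays the role of the random parities in~\cite{PR21,CF26}. The corresponding $\Gamma_x$ is a step function that jumps by $I_k$ at $t=2k-\theta$. Doing this independently at all sites gives a random environment, whose law we call $\mu_W$. By construction, \emph{every shift $T_f$ preserves $\mu_W$}. Least solutions are measurable, as they are reached by finitely many iterations of $\mathcal F$ from $G_B(\sigma-2d\|\omega\|)$. We write $\bar w_B$ for the mean of $w_B$ under $\mu_W$.

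From now on $N$ is a large parameter, and $W$, $L$ and $b$ are at most $N$. An event holds \emph{with overwhelming probability} (w.o.p.) if, for some $c>0$ and all large $N$, it fails with probability at most $e^{-N^c}$. Here $c$ and the threshold for $N$ may depend on $d$ and on fixed exponents such as $\eps$, but not on $W$, the cubes or the sources. We write $X\prec Y$ if $X\le N^\eps Y$ w.o.p.\ for each $\eps>0$. Hoeffding's inequality gives $\|\omega\|\prec\sqrt W$. Deterministically, $\|\omega\|\le CN$ and $\|w_B\|\le CN^3$.

The next lemma says that, within a window, changing $W$ only adds an independent source.

\begin{lemma}\label{window}
Let $W\le W'\le N$, let $\omega'\sim\mu_{W'}$, and let $h:B\to\R$ be deterministic. Say that $m$ lies \emph{in the window} if $\|m-h\|\le W$. There are an environment $\omega\sim\mu_W$ and a source $\nu$, functions of $\omega'$ and independent of each other, with the following properties. A function in the window has the same right-hand side in \eqref{super}, and the same retained masses, for $(\omega',\sigma)$ as for $(\omega,\sigma+\nu)$. Moreover $\|G_B\nu\|\prec\sqrt{W'}$.
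\end{lemma}
\begin{proof}
By shift invariance we may take $h\equiv W$. At each site, build $\omega$ from the phase and the first $W$ instructions of $\omega'$. For $t\in[0,2W]$ we then have $\omega'_x(t)=\omega_x(t)+Z_x$, where
\[
Z_x=-(1-J)^{-1}\sum_{W<k\le W'}X_{x,k}.
\]
The vectors $Z_x$ are independent of $\omega$, and their coordinates sum to zero. So $\nu(x)=\sum_{z\in B,\,z\sim x}Z_{z,x-z}$ has the required properties, apart from the bound. For the bound, write
\[
G_B\nu(y)=\sum_{z\in B}\sum_{e}\big(G_B(y,z+e)-G_B(y,z)\big)Z_{z,e}.
\]
By summation by parts, the squared coefficients add up to at most $4d\,G_B(y,y)$, which is $O(\log N)$. Hoeffding's inequality for the variables $X_{z,k}$ finishes the proof.
\end{proof}

\subsection{Recovering the stationary state}\label{link:subsec}
We now show that twisted stacks with a very long period reproduce the sandpile model.

\begin{lemma}\label{link}
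Let $N\ge L^{12}$. One can couple $\omega\sim\mu_N$, the sandpile model started from $\eta\sim\pi$, and i.i.d.\ uniform variables $\upsilon(x)\in[0,1)$, so that the following holds outside an event of probability $CL^{d+1}N^{-1/6}$. We have $\rho_V(\omega)=\eta+\upsilon$. For every cube $B\subseteq V$ and every $\sigma:B\to\mathbb N_0$ with $\|\sigma\|\le\sqrt N$,
\[
\big|2u_{B,\sigma}-\big(m^\omega_B(\iota_Bw_V+\sigma)-w_V\big)\big|\le2\quad\text{on }B .
\]
\end{lemma}
\begin{proof}
Let $\omega^0\sim\mu_N$, $M=\lceil N^{2/3}\rceil$ and $n=C_1L^2M$, where $C_1$ is a large integer. For large $N$ we have $n\le N/2$.

At a given site, $\xi(0)$ is a function of $\sum_{k=1}^NI_k$. The multinomial law of $\sum_{n<k\le N}I_k$ is within $C|v|/\sqrt N$, in total variation, of its translate by any integer vector $v$ of sum zero. Indeed, it suffices to move one unit between two coordinates, and conditioning on the others reduces this to a binomial law. Take for $v$ the difference between $\sum_{k=1}^nI_k$ and an independent copy. This shows that the joint law of $(I_k)_{1\le k\le n}$ and $\xi(0)$ is within $C\sqrt{n/N}$ of the product of its marginals. Hence there is an i.i.d.\ array $I^*$, independent of $(\theta_x,\xi_x(0))_{x\in V}$, such that $I^*_{x,k}=I_{x,k}$ for all $x\in V$ and $1\le k\le n$, outside an event of probability $CL^{d+1}N^{-1/6}$. We also discard the event $\|\omega^0\|>M/(8d)$.

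Independently of all this, take $\eta_0\sim\pi$ and i.i.d.\ uniform variables $\upsilon_0(x)\in[0,1)$. Put
\[
\sigma_0=\eta_0+\upsilon_0+M,\qquad
\lambda(x)=\sigma_0(x)+\theta_x+\sum_{z\in V,\,z\sim x}\omega^0_{z,x-z}(0),
\]
and let $\omega=T_{G_V\sigma_0}\omega^0$, which has law $\mu_N$. The fractional parts $\upsilon=\lambda-\lfloor\lambda\rfloor$ are i.i.d.\ uniform. Let $\eta$ be the stabilization of $\eta_0+\lfloor\lambda-\eta_0\rfloor^+$ using $I^*$. The added particles are independent of $(\eta_0,I^*)$. Therefore $\eta\sim\pi$, and the unused instructions are i.i.d.\ and independent of $\eta$. We use them to define $u_{B,\sigma}$.

Off the discarded events we have $\lambda\ge\eta_0$. The bounds in the proof of Lemma~\ref{least} also show that $m=m_V^{\omega^0}(\sigma_0)$ satisfies $0\le m\le m_V^{\omega^0}(\sigma_0+\sqrt N)\le n$. In this range, with $u=\lfloor(m+\theta)/2\rfloor$, equality in \eqref{super} reads
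\[
m(x)+\theta_x=\lambda(x)+\sum_{z\in V,\,z\sim x}\ \sum_{k=1}^{u(z)}I^*_{z,k}(x-z).
\]
Thus solutions correspond, in an order-preserving way, to the functions $u$ that turn $\lfloor\lambda\rfloor$ into a $\{0,1\}$-valued configuration in \eqref{balance}. By the least action principle, the least solution corresponds to the odometer. It retains the mass $m+\theta-2u=\eta+\upsilon$.

The same correspondence applies in $B$ when $\sigma$ is added and the values outside $B$ are kept fixed. Since $m+\theta-2u$ always lies in $[0,2)$, the increments of $m$ and $2u$ differ by at most $2$. Subtracting $G_V\sigma_0$ from the solutions turns $\omega^0$ into $\omega$ and $m$ into $w_V$, and leaves the increments unchanged.
\end{proof}

\section{Shifts and strategy for concentration}\label{conc:sec}
For $\gamma\ge0$, let $\mathsf P(\gamma)$ denote the statement that, under $\mu_W$,
\[
\|w_B-\bar w_B\|\prec b^\gamma+\sqrt W\qquad\text{for all }W\le N\text{ and all cubes }B\text{ of radius }b\le N .
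\]
We aim to prove $\mathsf P(\chi)$. In this section we show how $\mathsf P(\gamma)$, applied to small cubes, gives a bound for large ones.

\subsection{Bounded differences up to a shift}\label{shift:subsec}
Let $\omega=(\omega_1,\dots,\omega_n)$ have independent coordinates, and let $\omega^{(i)}$ be obtained by resampling the $i$-th one. Let $(T^i_t)_{t\in\R}$, $i=1,\dots,n$, be commuting measurable flows. We assume that each flow acts on each of the $n$ coordinates separately and preserves its law.

\begin{lemma}\label{shifted}
Let $X$ be bounded and measurable, and let $a_1,\dots,a_n>0$. Suppose that $t\mapsto X(T^i_t\omega)+a_it$ is non-decreasing for every $i$ and $\omega$. Put
\[
\Delta_i=\Ex\Big[\big(X(T^i_{-1}\omega^{(i)})-a_i-X(\omega)\big)^+\Big].
\]
Then, for all $A\ge\sum_ia_i^2$ and $t>0$,
\[
\Prob\big[|X-\Ex X|\ge t\big]\le2e^{-t^2/(2A)}+\frac{8t}A\sum_i\Delta_i .
\]
\end{lemma}
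With trivial flows this is a form of McDiarmid's inequality that tolerates rare exceptions, in the spirit of~\cite{War16}.
\begin{proof}
Fix $\lambda\in\R$ and let $\psi(x)=\min\{e^{\lambda x},1\}$, which is $|\lambda|$-Lipschitz. We prove by induction on $n$ that
\begin{equation}\label{induct}
\Ex\psi(X)\le\psi\Big(\Ex X+\frac\lambda2\sum_ia_i^2\Big)+4|\lambda|\sum_i\Delta_i .
\end{equation}
The lemma follows on applying \eqref{induct} to $X-\Ex X\mp t$ with $\lambda=\pm t/A$. The case $n=0$ is trivial.

Put $S_s=T^n_{-s/a_n}$. The function $s\mapsto X(S_s\omega)-s$ is non-increasing. Define the threshold
\[
Y(\omega)=\sup\{s:X(S_s\omega)>s\}.
\]
Then $\{Y>s\}\subseteq\{X\circ S_s>s\}\subseteq\{Y\ge s\}$. Since $S_s$ preserves the measure, $Y$ has the same law as $X$.

Define new flows by $\widetilde T^i_t=T^i_tS_{a_it}$. By commutativity,
\[
Y(\widetilde T^i_t\omega)+a_it=\sup\{s:X(T^i_tS_s\omega)+a_it>s\},
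\]
which is non-decreasing in $t$. It also follows that
\[
Y(\omega)<s<Y(\widetilde T^i_{-1}\omega^{(i)})-a_i
\quad\text{implies}\quad
X(S_s\omega)\le s<X(T^i_{-1}S_s\omega^{(i)})-a_i .
\]
The pair $(S_s\omega,S_s\omega^{(i)})$ has the law of $(\omega,\omega^{(i)})$. Taking probabilities and integrating over $s$, we get
\begin{equation}\label{errors}
\Ex\Big[\big(Y(\widetilde T^i_{-1}\omega^{(i)})-a_i-Y(\omega)\big)^+\Big]\le\Delta_i .
\end{equation}

The flow $\widetilde T^n$ is the identity. Let $\Ex_n$ denote averaging over $\omega_n$, and put $\bar Y=\Ex_nY$. By \eqref{errors} for $i=n$, symmetry and Jensen's inequality, $\Ex(|Y-\bar Y|-a_n)^+\le2\Delta_n$. Truncate $Y-\bar Y$ to $[-a_n,a_n]$ and subtract the $\Ex_n$-mean of the result. This gives a variable $Z$ with $\Ex|Y-\bar Y-Z|\le4\Delta_n$. By Hoeffding's lemma, $\Ex_ne^{\lambda Z}\le e^{\lambda^2a_n^2/2}$. Since $\min\{\cdot,1\}$ is concave,
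\[
\Ex\psi(X)=\Ex\psi(Y)\le\Ex\psi\big(\bar Y+\lambda a_n^2/2\big)+4|\lambda|\Delta_n .
\]
Finally, $\bar Y\circ\widetilde T^i_t=\Ex_n[Y\circ\widetilde T^i_t]$, because the flows act on $\omega_n$ separately and preserve its law. Hence $\bar Y+\lambda a_n^2/2$ satisfies the hypotheses on the first $n-1$ coordinates, with the flows $\widetilde T^i$. By \eqref{errors} and Jensen's inequality, its errors are at most $\Delta_i$. This proves \eqref{induct}.
\end{proof}

\subsection{Uniformity over boundary conditions}\label{net:subsec}
By \eqref{tilt}, the statement $\mathsf P(\gamma)$ controls $m_B^\omega(\sigma)$ for any fixed $\sigma$. The inflow that $B$ receives from a larger system is not fixed, as it depends on the environment in $B$. In one dimension this can be handled by a union bound over all inflows~\cite{JJM26}. Here there are too many, and we show that a much smaller family approximates all those that occur.

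For a cube $U$, let $\mathcal M^\omega(U)$ be the set of $m:U\to\R$ such that $\|m\|\le N^4$ and $m=m_B^\omega(\iota_Bm)$ on every cube $B$ with $B\cup\partial B\subseteq U$. By Lemma~\ref{least}, the restriction of $w_V(\omega)$ to any cube $U\subseteq V$ belongs to $\mathcal M^\omega(U)$.

\begin{lemma}\label{net}
Assume $\mathsf P(\gamma)$ and fix $\eps,\delta>0$. Let $\omega\sim\mu_W$, $H=N^\eps\sqrt W$ and $B=B(x,b)$, where $b\ge1$ and $b^\gamma\le\sqrt W$.
\begin{enumerate}[(i)]
\item There is a deterministic set $\mathcal H_B$ of at most $e^{N^\delta}$ sources, supported on the inner boundary of $B$, with the following property. W.o.p., for every $m\in\mathcal M^\omega(B(x,4b))$ there is $\beta\in\mathcal H_B$ with $|\iota_Bm-\beta|\le Hk_B$.
\item Let $\sigma$ be a fixed source, and let $\omega'\sim\mu_W$ be coupled with $\omega$ in any way. W.o.p., every $m\in\mathcal M^\omega(B(x,4b))$ satisfies
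\[
\big|m_B^{\omega'}(\iota_Bm+\sigma)-m-G_B\sigma\big|\le4H\quad\text{on }B,
\]
where the inflow is computed with $\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F=N^{\eps/2}\sqrt W$. By $\mathsf P(\gamma)$ and \eqref{tilt}, there is $c>0$ such that, for any fixed cube $B'$ of radius at most $b$ and any fixed source $\beta$, the bound
\begin{equation}\label{fixedsource}
\|m_{B'}^\omega(\beta)-G_{B'}\beta-\bar w_{B'}\|\le F
\end{equation}
fails with probability at most $e^{-N^c}$. We may assume that $\delta<c$ and $\|\omega\|\le F$. Put $\ell=N^{\delta/(2d)}$. We construct $\mathcal H_B$ recursively, with an error $H(b)$ in place of $H$.

If $b\le\ell$, take all integer-valued sources on the inner boundary that are bounded by $2N^4$. There are at most $N^{C\ell^d}\le e^{N^\delta}$ of them, and we can take $H(b)=2d$.

If $b>\ell$, cover $\partial B$ by at most $C\ell^d$ small cubes $B(z,b/\ell)$ with $z\in\partial B$. For each of them let $B'=B(z,b')$, where $b'=\lfloor b/2\rfloor$. Note that $B(z,4b')\subseteq B(x,4b)$. Require \eqref{fixedsource} for all the sources $\beta\pm H(b')k_{B'}$ with $\beta\in\mathcal H_{B'}$. By monotonicity, each $m$ then satisfies
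\[
|m-G_{B'}\beta-\bar w_{B'}|\le H(b')+F\quad\text{on }B'
\]
for some $\beta\in\mathcal H_{B'}$.

The function $G_{B'}\beta$ is thus bounded by $2N^4$, and it is harmonic in $B(z,b'-1)$. By the difference estimates for harmonic functions~\cite[Theorem~1.7.1]{Law91}, applied $k$ times, its differences of order $k$ in $B(z,b'/2)$ are at most $C_kN^4b^{-k}$. Hence on $B(z,b/\ell)$ it is within $C_kN^4\ell^{-k}$ of a polynomial of degree less than $k$. Choose $k=k(\delta)$ so that this error is at most $1$. Such polynomials form a space of bounded dimension, so those bounded by $3N^4$ on the small cube have a $1$-net of size $N^{C}$.

Consequently, on $\partial B$, every $m$ is within $H(b')+F+2$ of one of at most $N^{C\ell^d}$ deterministic functions $h$. Let $\mathcal H_B$ consist of the sources $y\mapsto\frac1{2d}\sum_{z\in\partial B,\,z\sim y}h(z)$. We can then take $H(b)=H(b')+(2d+3)F$.

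The recursion has $O(\log N)$ levels, so $H(b)\le H$ for large $N$. It uses \eqref{fixedsource} at most $N^Ce^{N^\delta}$ times. This proves (i).

For (ii), require \eqref{fixedsource} in $B$ for $\omega$ with the sources $\beta\pm Hk_B$, and for $\omega'$ with the sources $\beta\pm Hk_B+\sigma$, for all $\beta\in\mathcal H_B$. Then $m$ and $m_B^{\omega'}(\iota_Bm+\sigma)-G_B\sigma$ are both within $2H$ of $G_B\beta+\bar w_B$, for the $\beta$ given by (i).
\end{proof}

\subsection{Resampling a block}\label{block:subsec}
Let $j(z)$ now denote the distance from $z$ to $V^c$.

\begin{lemma}\label{blocks}
Suppose either that $r=1$, or that $r\ge1$, $\mathsf P(\gamma)$ holds and $r^\gamma\le\sqrt W$. Let
\[
(X,\phi)=\big(w_V(y),\,G_V(y,\cdot)\big)\ \text{ for some }y\in V,\qquad\text{or}\qquad(X,\phi)=\Big(-\sum_{x\in V}\rho_V(x),\,1\Big).
\]
Then, under $\mu_W$,
\[
|X-\Ex X|^2\prec W\sum_{z\in V}\min\{r,j(z)\}^{d-4}\,\phi(z)^2 .
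\]
\end{lemma}
\begin{proof}
Fix $\eps>0$ and let $H=N^\eps\sqrt W$. We partition $V$ into blocks $Q$, and give each block a source $\sigma_Q\ge0$.

A site $z$ with $j(z)\le4$ is a block by itself, with $\sigma_Q=2H\1_{\{z\}}$. If $r=1$ we treat all sites in this way. Otherwise, group the remaining sites according to the largest power of two $b\le\min\{r,j(z)/5\}$, and cut each group into blocks by a grid of mesh $\lceil b/2\rceil$. For such a block pick $x\in Q$, and put $B=B(x,b)$ and $\sigma_Q=24Hb^{-2}\1_B$. Then $Q\subseteq B(x,b/2)$ and $B(x,4b)\subseteq V$. On $B$, the quantity $\min\{r,j\}$ is comparable to $b$, so the cubes $B$ have bounded overlap.

Let $\omega'$ be obtained from $\omega$ by resampling the sites of $Q$, and let $\Gamma'$ be its output functions. Write $w=w_V(\omega)$. We claim that w.o.p.\ $m'=m_V^{\omega'}(-\sigma_Q)$ satisfies
\begin{equation}\label{compensate}
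m'(z)\le w(z)\quad\text{and}\quad\Gamma'_{z,e}(m'(z))\le\Gamma_{z,e}(w(z))\qquad\text{for all }z\in V,\ e\in\mathcal E.
\end{equation}
It suffices to find a supersolution $\tilde m$ for $(\omega',-\sigma_Q)$ that satisfies these inequalities. W.o.p.\ both environments are bounded by $H/(2d)$, and then $\Gamma'_{z,e}(t-2H)\le\Gamma_{z,e}(t)$ for all $t$. For a block of the first kind, $\tilde m=w-2H\1_Q$ therefore works.

For the other blocks, let $m''=m_B^{\omega'}(\iota_Bw-\sigma_Q)$. By \eqref{green1} we have $G_B\sigma_Q\ge6H$ on $Q$. So Lemma~\ref{net}(ii) gives $m''\le w-2H$ on $Q$ w.o.p. Set $\tilde m=\min\{w,m''\}$ on $B$ and $\tilde m=w$ elsewhere. This function satisfies the inequalities \eqref{compensate}, since $\Gamma'=\Gamma$ off $Q$. The right-hand side of \eqref{super} for $\tilde m$ is thus at most $w$ everywhere. On $B$ it is also at most $m''$, by the equation for $m''$. Hence $\tilde m$ is a supersolution, and the claim follows.

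Apply Lemma~\ref{shifted} with the blocks as coordinates, with the flows $T^Q_t=T_{tG_V\sigma_Q}$, and with $a_Q=\sum_z\sigma_Q(z)\phi(z)$. By \eqref{tilt} and \eqref{outflow}, the quantity $X(T^Q_t\omega)+a_Qt$ is either the value at $y$ or the total outflow of $m^\omega_V(t\sigma_Q)$. In both cases it is non-decreasing in $t$. Since $|X|\le N^C$, \eqref{compensate} gives $\Delta_Q\le N^Ce^{-N^c}$. By the Cauchy--Schwarz inequality and bounded overlap,
\[
\sum_Qa_Q^2\le A:=CH^2\sum_{z\in V}\min\{r,j(z)\}^{d-4}\phi(z)^2 .
\]
Taking $t=N^\eps\sqrt A$ in Lemma~\ref{shifted} completes the proof.
\end{proof}

We record what this gives for $w_V$. By \eqref{green2}, $\sum_zG_V(y,z)^2\le CL^{2\chi}\log^3N$. For $d\le3$ we also have $\sum_zj(z)^{d-4}G_V(y,z)^2\le C\log^4N$. Indeed, by \eqref{green1} and \eqref{green2}, the sum of $G_V(y,z)^2$ over the layer $j(z)=i$ is at most $Ci\log N$ when $d=2$, and at most $C\log^3N$ when $d=3$. So Lemma~\ref{blocks}, with $r=1$ or with $d\le3$, yields
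\begin{equation}\label{step}
\|w_V-\bar w_V\|\prec\sqrt W\,\big((L/r)^\chi+1\big).
\end{equation}

\section{Bounds on fluctuations and avalanches}\label{main:sec}
The main estimate is the following.

\begin{lemma}\label{mainlemma}
The statement $\mathsf P(\chi)$ holds.
\end{lemma}

Its proof uses one more lemma. It says that once $W$ exceeds the fluctuations of the least solution, increasing $W$ merely translates that solution.

\begin{lemma}\label{transfer}
Fix $\kappa>0$ and let $N^\kappa\le W\le W'\le\min\{N,W^{3/2}\}$. Suppose that $\|w_B-\bar w_B\|\le W/8$ w.o.p.\ under $\mu_W$. Then one can couple $\omega'\sim\mu_{W'}$, $\tilde\omega\sim\mu_W$ and a function $\varphi$ with $\|\varphi\|\prec\sqrt{W'}$ so that, for each fixed $g$ with $\|g\|\le W/4$, w.o.p.
\[
w_B(T_g\omega')=\varphi+w_B(T_g\tilde\omega)\qquad\text{and}\qquad\rho_B(T_g\omega')=\rho_B(T_g\tilde\omega).
\]
\end{lemma}

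Starting from $W\ge N^\kappa$, any larger value up to $N$ is reached in a number of such steps that is bounded in terms of $\kappa$. We prove Lemma~\ref{transfer} in \S\ref{transfer:subsec} and a local version of it in \S\ref{local:subsec}. The theorems are deduced in \S\ref{fluct:subsec} and \S\ref{aval:subsec}. First we show that Lemma~\ref{transfer} implies Lemma~\ref{mainlemma}.

\begin{proof}[Proof of Lemma~\ref{mainlemma}]
For $d\ge4$ this is \eqref{step} with $r=1$. Let $d\le3$. For $\alpha\in(0,\frac12]$, let $\mathsf Q(\alpha)$ be the statement
\[
\|w_V-\bar w_V\|\prec L^\chi W^\alpha+\sqrt W\qquad\text{for all }L,W\le N .
\]
By \eqref{step} with $r=1$, $\mathsf Q(\frac12)$ holds. We show that
\[
\mathsf Q(\alpha)\ \Longrightarrow\ \mathsf P(\gamma)\ \Longrightarrow\ \mathsf Q(\alpha/2),\qquad\text{where }\gamma=\frac\chi{1-\alpha}.
\]

Assume $\mathsf Q(\alpha)$. Fix $\kappa>0$ and put $W_0=\lceil N^\kappa L^\gamma\rceil$. Since $\chi+\alpha\gamma=\gamma$, for $W\le W_0$ we have
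\begin{equation}\label{almostP}
\|w_V-\bar w_V\|\prec N^{\kappa/2}L^\gamma+\sqrt W .
\end{equation}
If \eqref{almostP} holds for some $W\ge W_0$, then the hypothesis of Lemma~\ref{transfer} holds for that $W$. Taking $g=0$, we obtain \eqref{almostP} for $W\le W'\le\min\{N,W^{3/2}\}$, centred at the mean under $\mu_W$. Because $\|w_V\|\le CN^3$, the same bound holds when centred at the mean under $\mu_{W'}$. After boundedly many steps we have \eqref{almostP} for all $W\le N$. As $\kappa$ is arbitrary, $\mathsf P(\gamma)$ follows by translation invariance.

Assume $\mathsf P(\gamma)$, and take $r=W^{1/(2\gamma)}$ in \eqref{step}. Then $\sqrt W\,r^{-\chi}=W^{\alpha/2}$, which gives $\mathsf Q(\alpha/2)$.

Thus $\mathsf P(\gamma)$ holds for values of $\gamma$ arbitrarily close to $\chi$. Since radii are at most $N$, this is $\mathsf P(\chi)$.
\end{proof}

\subsection{Changing the period}\label{transfer:subsec}
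\begin{proof}[Proof of Lemma~\ref{transfer}]
Lemma~\ref{window} provides a solution for $\omega'$ in the window around $\bar w_B$. We must exclude solutions below that window. We do so by sliding the window up from far below, as in the no-passing rule of~\cite{Mid92}.

Let $\sigma=(1-P_B)g$ and $m'=m_B^{\omega'}(\sigma)$. For each integer $t\in[-N^4,0]$, apply Lemma~\ref{window} with $h=\bar w_B+t$ to obtain $(\omega^t,\nu^t)$, and put
\[
m_t=m_B^{\omega^t}(\sigma+tk_B+\nu^t).
\]
Since $\sqrt{W'}\le N^{-\kappa/4}W$, we have $\|G_B\nu^t\|\le W/8$ w.o.p. Now use \eqref{tilt}, the independence of $\omega^t$ and $\nu^t$, and the hypothesis. W.o.p., $\|m_t-\bar w_B-t\|\le W/2$ for all $t$. In particular, $m_t$ is a solution for $(\omega',\sigma+tk_B)$.

Suppose that $m'\ge\bar w_B+t-W$, as is certainly true for $t=-N^4$. Because $t\le0$, both $m'$ and $m_t$ are supersolutions for $(\omega',\sigma+tk_B)$, and so is their minimum. This minimum lies in the window. It is therefore a supersolution for $(\omega^t,\sigma+tk_B+\nu^t)$, and minimality of $m_t$ gives
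\[
m'\ge m_t\ge\bar w_B+(t+1)-W .
\]
By induction $m'\ge m_0$. As $m_0$ is a solution for $(\omega',\sigma)$, we conclude that $m'=m_0$. By \eqref{tilt}, the lemma holds with $\varphi=G_B\nu^0$ and $\tilde\omega=T_\varphi\omega^0$. The latter has law $\mu_W$, since $\varphi$ is independent of $\omega^0$.
\end{proof}

\subsection{The response of a smaller cube}\label{local:subsec}
\begin{lemma}\label{response}
For each $\kappa>0$ there is $K$ with the following property. Let $B=B(x,b)$, $b\ge1$, where either $B=V$ or $B(x,Kb)\subseteq V$. Let $\sigma$ be a source on $B$ such that $W_0:=\lceil N^\kappa(b^{2\chi}+\|G_B\sigma\|)\rceil\le N$. Then, under $\mu_N$,
\[
\big|m_B^\omega(\iota_Bw_V+\sigma)-w_V-G_B\sigma\big|\prec\sqrt{W_0}\quad\text{on }B .
\]
\end{lemma}
\begin{proof}
If $B=V$, the quantity to be bounded is $w_V(T_g\omega)-w_V(\omega)$, where $g=G_V\sigma$. Under $\mu_{W_0}$ it satisfies the bound by Lemma~\ref{mainlemma}. Lemma~\ref{transfer} carries the bound to $\mu_N$ in boundedly many steps, since $\varphi$ cancels.

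In the other case, let $\mathsf U(W,R)$ be the statement that, under $\mu_W$,
\[
\sup_{m\in\mathcal M^\omega(B(x,R))}\ \max_B\big|m_B^\omega(\iota_Bm+\sigma)-m-G_B\sigma\big|\prec\sqrt{W_0}.
\]
Lemma~\ref{net}(ii) gives $\mathsf U(W_0,4b)$. It suffices to show that $\mathsf U(W,R)$ implies $\mathsf U(W',4R)$ when $W_0\le W\le W'\le\min\{N,W^{3/2}\}$ and $4\le R/b\le C(\kappa)$. Boundedly many steps then give $\mathsf U(N,Kb)$.

Let $U=B(x,R)$ and $\omega'\sim\mu_{W'}$. Fix $\eps<\kappa/8$, and put $H=N^\eps\sqrt{W'}$, so that $H\le N^{-\kappa/8}W$. Take the set $\mathcal H_U$ of Lemma~\ref{net} for $\omega'$. For each $\beta\in\mathcal H_U$, apply Lemma~\ref{window} in $U$ with $h=G_U\beta+\bar w_U$, the mean being taken under $\mu_W$. This gives $(\omega,\nu)$. With $f=G_U(\beta+\nu)$, we have $T_f\omega\sim\mu_W$. By Lemmas~\ref{mainlemma} and~\ref{transfer}, w.o.p.\ the four functions
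\[
m_U^{\omega'}(\beta\pm Hk_U),\qquad m_U^\omega(\beta\pm Hk_U+\nu)
\]
are within $W/2$ of $h$. By hypothesis, w.o.p.\ the supremum in $\mathsf U(W,R)$ for the environment $T_f\omega$ is at most $N^\eps\sqrt{W_0}$. The failure probabilities do not depend on $\delta$. Choosing $\delta$ small, we may assume that these events hold for all $\beta$ at once.

Let $m\in\mathcal M^{\omega'}(B(x,4R))$, and choose $\beta$ with $|\iota_Um-\beta|\le Hk_U$. By monotonicity, both $m|_U=m_U^{\omega'}(\iota_Um)$ and $m_U^\omega(\iota_Um+\nu)$ are within $W/2$ of $h$. Each therefore solves the equation of the other, and so they are equal. By Lemma~\ref{least},
\[
m-f=m_U^{T_f\omega}(\iota_Um-\beta)\in\mathcal M^{T_f\omega}(U).
\]

Now add $\sigma$ and take the least solution in $B$, keeping the values of $m$ outside $B$. Do this for $\omega'$, obtaining $m_1$, and for $\omega$ with the extra source $\nu$, obtaining $m_2$. By Lemma~\ref{net}(ii), $m_1$ is within $4H$ of $m+G_B\sigma$. By the bound for $T_f\omega$, $m_2$ is within $N^\eps\sqrt{W_0}$ of $m+G_B\sigma$. So both lie in the window, and as before they are equal. Hence $m_1$ satisfies the second bound too, which proves $\mathsf U(W',4R)$.
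\end{proof}

\subsection{Fluctuations of the stationary state}\label{fluct:subsec}
\begin{proof}[Proof of Theorem~\ref{fluctuations}]
We may assume that $\eps<1$ and that $p\ge d$ is an integer. Put $q=12(d+p+1)$, $N=L^q$ and $\kappa=\eps/q$, so that $N^\kappa=L^\eps$. The coupling of Lemma~\ref{link} fails with probability $o(L^{-p})$. Part (ii) follows from that lemma and Lemma~\ref{response}.

For (i), put $W=\lceil N^\kappa L^\chi\rceil$, and apply Lemma~\ref{blocks} to $X=-\sum_x\rho_V(x)$ under $\mu_W$. If $d\ge4$, take $r=1$, which gives $|X-\Ex X|^2\prec L^{d+\eps}$. If $d\le3$, take $r=W^{1/(2\chi)}$, as Lemma~\ref{mainlemma} allows. Then $r^{d-4}=1/W$, and since $\chi\le1$,
\[
|X-\Ex X|^2\prec W\Big(\frac{L^d}W+L^{d-1}\sum_{i=1}^{L+1}i^{d-4}\Big)\prec L^{d+\eps}.
\]
By Lemmas~\ref{mainlemma} and~\ref{transfer}, the laws of $\rho_V$ under $\mu_W$ and $\mu_N$ differ by at most $e^{-N^c}$ in total variation. By Lemma~\ref{link} and Hoeffding's inequality for $\sum_x\upsilon(x)$, the variable $|\eta|$ is then within $L^{d/2+2\eps/3}$ of a constant, with probability $1-o(L^{-p})$. Since $|\eta|\le|V|$ and $p\ge d$, we may replace the constant by $\Ex|\eta|$.
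\end{proof}

\subsection{From fluctuations to avalanches}\label{aval:subsec}
\begin{proof}[Proof of Theorem~\ref{avalanches}]
Write $D_+=d+\chi=(d+4)/2$. Part (i) follows by summing Theorem~\ref{fluctuations}(ii) over $B=V$, with $\sigma$ a single particle.

For (iv), let $Z$ be the number of particles lost in one step. By stationarity $\Ex Z=1$. We always have $Z\le|V|+1$. Applying Theorem~\ref{fluctuations}(i) before and after the step, we find that $Z\le3L^{d/2+\eps/2}$ outside an event of probability $2L^{-d-1}$. Hence $1\le3L^{d/2+\eps/2}\,\Prob[Z\ge1]+o(1)$.

For (ii) and (iii), fix a small $\kappa>0$ and an integer $r\in[L^\kappa,L^{1-\kappa}]$. Let
\[
\Lambda=B(0,r)\cap\lfloor r^{1/2-\kappa/d}\rfloor\Z^d ,
\]
so that $|\Lambda|$ has order $r^{d/2+\kappa}$. Take $K$ from Theorem~\ref{fluctuations}, with $\kappa^2/4$ in place of $\eps$ and with $p=d$. For large $L$, at least half of the sites $x\in V$ satisfy $B(x,4Kr)\subseteq V$. For such an $x$, let $B=B(x,4r)$ and $\sigma=\1_{x+\Lambda}$. By \eqref{green2} and \eqref{green3},
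\[
\|G_B\sigma\|\le Cr^{\chi+\kappa}\log r,\qquad G_B\sigma\ge cr^{\chi+\kappa}\quad\text{on }B(x,2r).
\]
Since $L^{\kappa^2/4}\le r^{\kappa/4}$, the error in Theorem~\ref{fluctuations}(ii) is $o(r^{\chi+\kappa})$. Thus, with probability at least $\frac12$, every site of $B(x,2r)$ topples at least $r^\chi$ times when $\eta+\sigma$ is stabilized in $B$. The same then holds when it is stabilized in $V$.

By the abelian property, we may add the particles of $\sigma$ one at a time and stabilize in $V$ after each. Every one of the resulting avalanches starts from $\pi$. On the event above, their sizes add up to at least $r^{D_+}$, and at least one of them has radius at least $r$. Writing $\Prob_y$ and $\Ex_y$ for a stationary avalanche started at $y$, we get
\[
\sum_{y\in x+\Lambda}\Prob_y[\mathsf R\ge r]\ge\frac12,\qquad
\sum_{y\in x+\Lambda}\Ex_y\big[\min\{\mathsf S,r^{D_+}\}\big]\ge\frac{r^{D_+}}2 .
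\]
Sum these inequalities over the admissible $x$. Each $y$ appears at most $|\Lambda|$ times, so
\[
\Prob[\mathsf R\ge r]\ge cr^{-d/2-\kappa},\qquad\Ex\big[\min\{\mathsf S,r^{D_+}\}\big]\ge cr^{2-\kappa}.
\]
For $\kappa$ small enough in terms of $\eps$, the first bound gives (iii). The second gives (ii) on taking $r=\lfloor s^{(1-\kappa)/D_+}\rfloor$, because $2/D_+=4/(d+4)$.
\end{proof}

\end{document}
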